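\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}\newcommand{\cY}{\mathcal Y}
\newcommand{\sx}{\mathsf x}\newcommand{\tr}{\mathsf T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\vol}{vol}

\title{Large deviation principles for the eigenvectors of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
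\begin{abstract}
We prove a large deviation principle at speed $N$ for the eigenvalue--eigenvector
pairs of a real Wigner matrix whose entries have an arbitrary compactly supported
law, random signs included. It holds throughout the spectrum. It describes jointly
the eigenvalue, the macroscopic coordinates of the eigenvector and the empirical
distribution of the rescaled coordinates, and the rate function is explicit.

Delocalized deviations cost the same as for a uniformly random unit vector,
whatever the law of the entries. The cost of localization depends on the law, and
it differs from the Gaussian cost already for random signs.

The proof counts approximate eigenvectors with a prescribed localized part. A local
limit lower bound in dimension $N$ and an extremal argument for a determinant then
produce exact eigenvectors without any smoothness assumption.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
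\tableofcontents

\section{Introduction}

\subsection{Background}
Eigenvectors of random matrices serve as models for the states of disordered
quantum systems, and they underlie spectral algorithms on random graphs; see the
survey \cite{OVW}. In both settings one wants to know how unlikely it is that some
eigenvector is atypical, for instance that it puts a fixed share of its mass on a
few coordinates. This paper computes such probabilities on the exponential scale.

Let $(X_{ij})_{i\le j}$ be independent with a common law $\mu$ of mean zero and
variance one. Put $X_{ji}=X_{ij}$ and
\begin{equation}\label{model}
H_{ij}=N^{-1/2}X_{ij}\quad(i\ne j),\qquad H_{ii}=(2/N)^{1/2}X_{ii},
\qquad 1\le i,j\le N.
\end{equation}
For Gaussian $\mu$ this is the Gaussian Orthogonal Ensemble (GOE), and each
eigenvector is uniform on the sphere. We recall what is known for other laws.

\subsubsection*{Delocalization and fluctuations}
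Delocalization was first proved by Erd\H{o}s, Schlein and Yau \cite{ESY}. Benigni
and Lopatto \cite{BL22} obtained the optimal bound on the largest coordinate, and
Osman \cite{Osm} has found its Gumbel fluctuations and the precise polynomial
decay of its tail. Projections of eigenvectors are asymptotically Gaussian
\cite{BY,BL26}. These results do not reach probabilities of order $e^{-cN}$.

\subsubsection*{Exponential bounds}
Strongly localized eigenvectors are excluded with probability $1-e^{-cN}$ in
\cite{ESY}. Rudelson and Vershynin \cite{RV16} proved with the same kind of
probability that every set of $\eps N$ coordinates carries some mass. The
exponents in these bounds are not sharp. A sharp exponent has been announced for a
related event of an arithmetic nature, the singularity of a symmetric sign matrix
\cite{OAI}.

\subsubsection*{Large deviations}
For the GOE, the large deviation principle (LDP) for the empirical distribution of
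the coordinates of an eigenvector goes back to \cite{BDG}. Biroli and Guionnet
\cite{BG} treated the top eigenvector of a spiked Gaussian matrix, and remarked
that large deviations of eigenvectors were understood only for Gaussian ensembles.
Beyond the Gaussian case, progress has concerned outliers. Guionnet and Husson
\cite{GH} showed that the largest eigenvalue has the GOE rate for sharp
sub-Gaussian laws, such as random signs. Cook, Ducatez and Guionnet \cite{CDG}
obtained an LDP for a much wider class. Their key step is a joint upper bound for
the largest eigenvalue and the large coordinates of its eigenvector, proved by
restricting a spherical integral to vectors with a given localized part. Han
\cite{Han} recently found the upper tail of the spectral radius for classes of
non-Hermitian matrices.

The lower bounds in \cite{GH,CDG,Han} tilt the matrix so that an eigenvalue
separates from the rest of the spectrum. This mechanism is absent in the bulk. To
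our knowledge, no LDP for bulk eigenvectors was known for any non-Gaussian Wigner
matrix.

\subsection{Contributions}
We prove such an LDP for all compactly supported laws.

\begin{theorem*}[Informal; see Theorem \ref{thm:main} and Corollaries
\ref{cor:univ} and \ref{cor:loc}]
The probability that $H$ has a unit eigenvector $v$ with eigenvalue near $\la$,
with macroscopic coordinates near $w$, and with the empirical law of the
$\sqrt Nv_i$ near $\nu$, is $e^{-NI(\la,w,\nu)+o(N)}$ for an explicit function $I$.
\begin{itemize}
\item (Universality.) If $\nu$ carries all the mass of $v$ and $|\la|\le2$, then
$I$ is the relative entropy of $\nu$ with respect to the standard Gaussian law.
\item (Non-universality.) The cost of localization depends on $\mu$. For random
signs and $\la=0$, a single macroscopic coordinate $t$ costs $t^2/(2-2t^2)$,
against $-\frac12\log(1-t^2)$ for the GOE. An almost sparse eigenvector has
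probability about $2^{-N}$.
\end{itemize}
\end{theorem*}

\subsection{New ingredients of the proof}
From \cite{CDG} we take the idea of fixing the localized part of the vector before
averaging over the matrix, and then treating the localized, cross and delocalized
blocks separately. The spherical integral used there does not detect bulk
eigenvectors. We replace it by the volume of the set of approximate eigenvectors.
This is a smoothed form of the Kac--Rice formula (compare \cite{ABC}). A Gaussian
weight on the residual of the eigenvector equation also appears in \cite{Han}, at
fixed precision and for outliers. Two further ingredients are needed in the bulk.
\begin{enumerate}
\item We prove a lower bound, sharp up to $e^{o(N)}$, for the probability that a
vector solves all $N$ eigenvector equations to precision $N^{-20}$. The entries
are steered one at a time, in a discrete version of the Brownian bridge drift
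(compare \cite{Leh}).
\item We show that the resulting eigenvalue can be isolated at cost $e^{o(N)}$,
by choosing a few diagonal entries to maximize a determinant. The preparatory
step adds rows one at a time, as in \cite{CTV}. It plays the role that unique
continuation plays in the Anderson--Bernoulli model \cite{BK}.
\end{enumerate}

\subsection{Structure of the paper}
Section \ref{sec:results} states the results and Section \ref{sec:open} lists open
questions. Sections \ref{sec:ideas} and \ref{sec:notation} give an outline and
notation. Section \ref{sec:high} derives the results from a local upper bound,
proved in Sections \ref{sec:annealed}--\ref{sec:upper}, and a local lower bound,
proved in Sections \ref{sec:steer}--\ref{sec:lower}.

\section{Main results}\label{sec:results}

\subsection{Model assumptions}
Throughout, $H$ is given by \eqref{model}, and $\mu$ is compactly supported with
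mean zero and variance one. It may be discrete or asymmetric. Let
$X=(X_1,X_2,\dots)$ have independent coordinates of law $\mu$. Let
$\Lambda(t)=\log\E e^{tX_1}$, with Legendre transform $\Lambda^*$. Define
\begin{equation}\label{cpm}
c_\pm=\inf_m\frac{\sum_{i,j}\Lambda^*(m_{ij})}{2\la_{\max}(\pm m)^2},\qquad
c(\theta)=\begin{cases}c_+\theta^2,&\theta\ge0,\\c_-\theta^2,&\theta<0,\end{cases}
\end{equation}
where $m$ ranges over real symmetric matrices of any size with
$\la_{\max}(\pm m)>0$. By Hoeffding's lemma $\Lambda^*(x)/x^2$ is bounded below,
and it tends to $\frac12$ as $x\to0$. Hence $0<c_\pm\le\frac14$. If $\mu$ is sharp
sub-Gaussian, meaning $\Lambda(t)\le t^2/2$, then $c_\pm=\frac14$.

\subsection{The rate function}
Let $\mathcal W$ be the unit ball of $\ell^2(\N)$, where two sequences are
identified if they have the same nonzero entries, with multiplicity, up to order.
The distance between two classes is the infimum of $\|w-w'\|_\infty$ over
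representatives. Let $\mathcal P$ be the set of laws on $\R$ with second moment at
most one, with the bounded Lipschitz metric. Both spaces are compact. The
\emph{profile} of a unit vector $v\in\R^N$ is
\[
(v,L_v)\in\mathcal W\times\mathcal P,\qquad L_v=\frac1N\sum_{i=1}^N\delta_{\sqrt Nv_i}.
\]
If $Hv=\la v$, we call $(\la,v,L_v)\in\mathcal X:=\R\times\mathcal W\times\mathcal P$
a \emph{state} of $H$. The state is \emph{simple} if $\la$ is a simple eigenvalue.

For $(\la,w,\nu)\in\mathcal X$ put
\[
a=\|w\|^2,\qquad s=\int y^2\,d\nu(y),\qquad\beta=1-a,\qquad\alpha=1-a-s.
\]
For a limit of profiles, $\alpha$ is the mass carried by coordinates that are
$o(1)$ but much larger than $N^{-1/2}$. When $s>0$ and $\alpha\ge0$, define
\begin{align}
g(\theta)&=\frac{[\la(s-a)-\alpha(\la-\theta)]^2}{4s^2}
+\frac{\alpha(\la-\theta)^2}{2s}-\frac{\la^2a^2}{2s\beta},
\qquad G=\min_{\theta\in\R}\{g(\theta)+c(\theta)\},\label{defG}\\
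K_z&=\la\ip zw-\int\log\E\exp\Big(y\ip zX-\frac{\ip wX^2}{2\beta}\Big)d\nu(y),
\qquad K=\sup_zK_z.\label{defK}
\end{align}
Here $z$ ranges over finitely supported sequences. By Jensen's inequality one may
take $z_j=0$ when $w_j=0$, so $K$ does not depend on the representative of $w$. The
function $G$ is continuous in $(a,s)$. If $c_\pm=\frac14$, minimizing the quadratic
gives $G=\frac14\la^2(2-\beta^{-2})$.

Let $h(\nu)\in[-\infty,\infty)$ be the differential entropy, $\sigma$ the
semicircle law on $[-2,2]$, and $V(\la)=\int\log|\la-x|\,d\sigma(x)$. Set
\begin{equation}\label{defI}
I(\la,w,\nu)=\begin{cases}
\frac12\log(2\pi\beta)-h(\nu)-V(\la)+G+K&\text{if $\alpha\ge0$ and $h(\nu)>-\infty$},\\
-\log\P(\ip wX=0)&\text{if $\la=0$, $a=1$, $s=0$},\\
+\infty&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{The large deviation principle}
\begin{theorem}\label{thm:main}
The function $I$ is a good rate function on $\mathcal X$. For closed
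$F\subset\mathcal X$ and open $O\subset\mathcal X$,
\begin{align*}
\limsup_{N\to\infty}\frac1N\log\P(H\text{ has a state in }F)&\le-\inf_FI,\\
\liminf_{N\to\infty}\frac1N\log\P(H\text{ has a simple state in }O)&\ge-\inf_OI.
\end{align*}
In particular, for any measurable choice of eigenbasis, the state of an
eigenvector with uniformly random index and sign satisfies the LDP with speed $N$
and rate function $I$.
\end{theorem}

\subsection{Universality for delocalized eigenvectors}
Write $\gamma$ for the standard Gaussian law, $\Ent$ for relative entropy and
$W_2$ for the quadratic Wasserstein distance. Recall that $\la^2/4-1/2-V(\la)$
vanishes on $[-2,2]$ and is the GOE rate for an outlier at $\la$ elsewhere. Below,
$\lim_\delta\lim_N$ means that the formula holds with $\liminf_N$ and with
$\limsup_N$.

\begin{cor}\label{cor:univ}
\textup{(a)} If $s=1$, then $I(\la,0,\nu)=\Ent(\nu|\gamma)+\la^2/4-1/2-V(\la)$, and
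\[
\lim_{\delta\downarrow0}\lim_{N}\frac1N\log\P\big(W_2(L_v,\nu)<\delta
\text{ for some unit eigenvector }v\big)=-\Ent(\nu|\gamma).
\]
\textup{(b)} The zero set of $I$ is $[-2,2]\times\{0\}\times\{\gamma\}$. Hence for
each $\eps>0$ there is $c>0$ such that for large $N$, with probability at least
$1-e^{-cN}$, all unit eigenvectors satisfy $W_2(L_v,\gamma)\le\eps$.
\end{cor}

\subsection{The cost of localization}
\begin{cor}\label{cor:loc}
\textup{(a)} If $\|w\|<1$, then
\[
\min_\nu I(0,w,\nu)=-\log\E\exp\Big(-\frac{\ip wX^2}{2(1-\|w\|^2)}\Big).
\]
\textup{(b)} For $t\in(0,1)$, the number $J(t)=\inf\{I(\la,w,\nu):\|w\|_\infty\ge t\}$
lies in $(0,\infty)$. For all but countably many $t$,
\[
\P(\|v\|_\infty\ge t\text{ for some unit eigenvector }v)=e^{-NJ(t)+o(N)}.
\]
\textup{(c)} Let $p_{N,\delta}$ be the probability that some unit eigenvector is
within distance $\delta$ of a vector with at most $\delta N$ nonzero coordinates.
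Then
\[
\lim_{\delta\downarrow0}\lim_Np_{N,\delta}^{1/N}=\sup_{\|w\|=1}\P(\ip wX=0).
\]
\end{cor}

For random signs the limit in (c) is $\frac12$, attained at $w=(1,1)/\sqrt2$, and
(a) with $w=(t)$ gives $t^2/(2-2t^2)$. So random signs, which share the GOE rate
for the largest eigenvalue, do not share it for localized eigenvectors.

\section{Outlook and open questions}\label{sec:open}

\subsubsection*{A prescribed index}
Our lower bound prescribes the position of the eigenvalue, but not its exact rank
in the spectrum. We expect the same rate for the $k_N$-th eigenvector whenever
$k_N/N$ converges in $(0,1)$, but we do not prove this.

\subsubsection*{Other ensembles}
For unbounded sub-Gaussian laws, single large entries should add a term to the
rate, as they do in \cite{CDG}. Matrices with zero diagonal would need a
replacement for the last step of Proposition \ref{prop:gap}.

\section{Proof ideas}\label{sec:ideas}
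This section is informal and is not used in the proofs.

\subsection{Counting approximate eigenvectors}
If $Hv=\la v$, the vectors $u$ near $v$ with $\|(H-\la)u\|\le\eps$ fill an
ellipsoid of volume about $(2\pi e\eps^2/N)^{N/2}e^{-NV(\la)}$. The probability of
a state should therefore be $\int\P(\|(H-\la)u\|\le\eps)\,du$, taken over vectors
with the given profile, divided by this volume. The domain of integration supplies
the term $h(\nu)$.

\subsection{Restricting the localized part}
Split the coordinates of $u$ into macroscopic, intermediate and delocalized sets
$S$, $M$ and $D$. The entries in $D\times(D\cup M)$ behave like Gaussian ones and
give $g(\theta)+\frac12\log(2\pi\beta)$. The block $M\times M$ may act on $u_M$
like a scalar $\theta$, at cost $c(\theta)$. The rows in $S$ feel the whole law
$\mu$ and give $K$.

\subsection{From approximate to exact eigenvectors}
In the bulk, precision $\eps$ only says that $u$ is nearly a combination of about
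$\eps N$ eigenvectors. For the lower bound we therefore work at precision
$N^{-20}$. We give $u$ a short, geometrically decaying tail, so that the
equations can be corrected at ever finer scales. We also let $u$ vanish on a set
$T$ of $N^{9/10}$ coordinates. The diagonal entries in $T$ do not affect $Hu$, and
we use them to push all other eigenvalues $N^{-12}$ away from $\la$.

\section{Notational conventions}\label{sec:notation}
The norm $\|\cdot\|$ is the Euclidean or the operator norm. We write $u_J$ and
$H_{JJ'}$ for restrictions, and $w^{(k)}$ for the first $k$ coordinates of $w$,
which we order by decreasing modulus. Constants $c,C>0$ may depend on $\mu$ and on
the parameters fixed in each argument, and $N$ is always large. Note that
$\|H\|\le C\sqrt N$.

We use Sanov's theorem, the Gibbs variational principle and the inequalities of
Azuma and Paley--Zygmund without comment; see \cite{DZ} for the first two. We also
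use the following facts. Let $\hat\mu_H$ be the empirical spectral measure and
$d_K$ the Kolmogorov distance.
\begin{itemize}
\item A convex $1$-Lipschitz function of independent variables of law $\mu$
deviates by $x$ from its mean with probability at most $Ce^{-cx^2}$ \cite{Tal}.
\item $\|H\|\to2$ in probability \cite{FK}, and
$d_K(\E\hat\mu_H,\sigma)=O(N^{-1/4})$ \cite{Bai}.
\item If $Z$ has independent, centered, uniformly sub-Gaussian coordinates of
variance one, and $P$ is an orthogonal projection of rank $n$, then
$\P(\|PZ\|^2\le n/2)\le2e^{-cn}$ \cite{RV13}.
\end{itemize}

\begin{lemma}\label{lem:spec}
\textup{(a)} For fixed $x>0$, $\limsup_N\frac1N\log\P(\|H\|\ge2+x)\le-cx^2$.

\textup{(b)} The event $\cG=\{d_K(\hat\mu_H,\sigma)\le CN^{-1/8}\}$ has probability
at least $1-e^{-cN^{3/2}}$. On $\cG$, for fixed $\la$ and $N^{-21}\le t\le1$,
\begin{equation}\label{logdet}
\int\log\max(|x-\la|,t)\,d(\hat\mu_H-\sigma)(x)=O(N^{-1/8}\log N).
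\end{equation}
\end{lemma}

\begin{proof}
Part (a) follows from the first two facts. For (b), let $f_x(t)=(t-x)_+$. The trace
of $f_x(H)$ is convex and $O(1)$-Lipschitz in the $X_{ij}$ \cite{GZ}. So
$\hat\mu_H(f_x)$ is within $N^{-1/4}$ of its mean, except with probability
$Ce^{-cN^{3/2}}$. Apply this for all $x\in\eta\mathbb Z\cap[-3,3]$ with
$\eta=N^{-1/8}$, and compare indicators of half-lines with the functions
$(f_x-f_{x+\eta})/\eta$. Finally, the integrand in \eqref{logdet} has total
variation $O(\log N)$ on $[-C\sqrt N,C\sqrt N]$.
\end{proof}

\section{Proofs of the main results}\label{sec:high}
For $\sx\in\mathcal X$, let $\cE(\sx,\delta)$ be the event that $H$ has a state
within distance $\delta$ of $\sx$. Let $\cE^\circ(\sx,\delta)$ be the event that it
has such a simple state. Put
\[
I^+(\sx)=-\lim_{\delta\downarrow0}\limsup_N\frac1N\log\P(\cE(\sx,\delta)),\qquad
I^-(\sx)=-\lim_{\delta\downarrow0}\liminf_N\frac1N\log\P(\cE^\circ(\sx,\delta)).
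\]
Both functions are lower semicontinuous by construction, and $0\le I^+\le I^-$.

\begin{prop}[Local upper bound]\label{prop:upper}
$I^+\ge I$.
\end{prop}

\begin{prop}[Local lower bound]\label{prop:lower}
$I^-\le I$.
\end{prop}

These are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\subsection{Proof of Theorem \ref{thm:main}}
The two propositions give $I=I^+=I^-$. So $I$ is nonnegative and lower
semicontinuous. By Lemma \ref{lem:spec}(a), $I\ge c\la^2$ for large $|\la|$, so its
level sets are compact. The bound for open sets is immediate. For closed $F$,
cover the compact set $F\cap\{|\la|\le\Theta\}$ by finitely many small balls, use
Lemma \ref{lem:spec}(a) for the rest, and let $\Theta\to\infty$. A random index and
sign select a given simple state with probability at least $1/(2N)$, which gives
the last claim.\qed

\subsection{Proof of Corollary \ref{cor:univ}}
If $s=1$, then $I=\infty$ unless $w=0$. In that case $G=\la^2/4$, and $K=0$ by
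Jensen's inequality. This gives the formula in (a). Among laws with second moment
one, weak convergence is equivalent to $W_2$ convergence. The limit in (a) now
follows from the theorem and the goodness of $I$.

For (b) it remains to show that $I>0$ when $s<1$. If $|\la|>2$, use Lemma
\ref{lem:spec}(a). If $|\la|\le2$, we use an argument in the spirit of \cite{ESY}.
Fix a small $\eta$, and then a much smaller $\delta'$. Suppose that $H$ has a state
$(\la',v,L_v)$ close enough to $(\la,w,\nu)$. The set $J$ of the
$\lfloor\delta'N\rfloor$ largest coordinates of $v$ then satisfies
$\|v_J\|^2\ge(1-s)/2$. Let $P_J$ be the spectral projection of $H_{J^cJ^c}$ on
$[\la-\eta,\la+\eta]$. The eigenvector equation gives
\begin{equation}\label{esy}
\|P_JH_{J^cJ}v_J\|\le2\eta.
\end{equation}
By Lemma \ref{lem:spec}, outside an event of probability $e^{-cN}$ we have
$\|H\|\le3$, and $P_J$ has rank at least $c\eta^{3/2}N$ for every $J$ of this size.
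For a fixed $J$ with this property and a fixed unit $\phi\in\R^J$, the third fact
in Section \ref{sec:notation} gives $\|P_JH_{J^cJ}\phi\|\ge c\eta^{3/4}$, except
with conditional probability $2e^{-c\eta^{3/2}N}$. For small $\delta'$ we can take
a union bound over $J$ and an $\eta$-net of vectors $\phi$. Then the left side of
\eqref{esy} is at least $\|v_J\|(c\eta^{3/4}-3\eta)>2\eta$. So such a state has
exponentially small probability, and $I>0$. The last claim in (b) follows because
a good rate function attains its infimum on closed sets.\qed

\subsection{Proof of Corollary \ref{cor:loc}}
(a) At $\la=0$ we have $G=0$, $V(0)=-\frac12$, $K\ge K_0$, and
$h(\nu)\le\frac12\log(2\pi e\beta)$. So $I\ge K_0$, which is the stated value. For
the centered Gaussian law $\nu=\gamma_\beta$ of variance $\beta$, the entropy bound
is an equality. Moreover $K=K_0$, since $K_z$ is concave in $z$ with zero gradient
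at $z=0$. Thus
\begin{equation}\label{center}
I(0,w,\gamma_\beta)=-\log\E e^{-\ip wX^2/(2\beta)}.
\end{equation}

(b) We have $J(t)>0$ by Corollary \ref{cor:univ}(b), and $J(t)<\infty$ by (a). The
two bounds of the theorem agree at continuity points of the monotone function $J$.

(c) An eigenvector as in the statement has $L_v$ within $O(\delta)$ of $\delta_0$.
By goodness, the upper bound of the theorem tends to
$-\inf_{\la,w}I(\la,w,\delta_0)$ as $\delta\downarrow0$. Conversely, if $\|w\|=1$,
a unit vector close enough to $w$ in $\mathcal W$ is within $\delta$ of a vector
with a bounded number of nonzero coordinates. Now use \eqref{defI}.\qed

\section{Annealed estimates for restricted vectors}\label{sec:annealed}

\subsection{The covariance of the free entries}\label{sec:cov}
Let $u\in\R^N$ vanish outside a disjoint union $S\cup M\cup D$. Put
\[
y=\sqrt Nu,\qquad r=(H-\la)y,\qquad\xi_l=\sum_{j\in S}u_jX_{jl}\quad(l\notin S).
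\]
Call a pair $e=(i,l)$ with $i\le l$ \emph{free} if both indices lie in $D\cup M$
and at least one lies in $D$. Let $A_{il}=u_l\mathbf e_i+u_i\mathbf e_l$ for $i<l$,
and $A_{ll}=\sqrt2u_l\mathbf e_l$. Then
\begin{equation}\label{resid}
r_{D\cup M}=\sum_{e\text{ free}}A_eX_e-b,\qquad
b_D=\la y_D-\xi_D,\qquad b_M=\la y_M-\xi_M-H_{MM}y_M.
\end{equation}
The vector $b$ does not depend on the free entries. Let
$\Sigma=\sum_{e\text{ free}}A_eA_e^\tr$, $s'=\|u_D\|^2$, $\alpha'=\|u_M\|^2$ and
$\beta'=s'+\alpha'$.

\begin{lemma}\label{lem:cov}
Suppose $s'\ge s_0>0$ and $\beta'\le2$. With constants depending on $s_0$:

\textup{(a)} $\Sigma\succeq c$, and $\log\det\Sigma=|D|\log\beta'+|M|\log s'+O(1)$.

\textup{(b)} If $t=\Sigma^{-1}f$, then $t_D=f_D/\beta'+O(\|f\|)u_D$ and
$t_M=f_M/s'+O(\|f\|)u_M$, where each $O(\cdot)$ is a scalar.

\textup{(c)} Let $b^\theta=(b_D,(\la-\theta)y_M)$ and $p=\ip{\xi_D}{y_D}/N$. Then
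\begin{equation}\label{quad}
\frac{\ip{b^\theta}{\Sigma^{-1}b^\theta}}{2N}
=\frac{\|\xi_D\|^2}{2\beta'N}-\frac{p^2}{2s'\beta'}
+\frac{[\la s'-p-\alpha'(\la-\theta)]^2}{4s'^2}+\frac{\alpha'(\la-\theta)^2}{2s'}.
\end{equation}
\end{lemma}

When $p=\la a$ and $(s',\alpha')=(s,\alpha)$, the last three terms add up to
$g(\theta)$.

\begin{proof}
For any index set $J$,
\begin{equation}\label{complete}
\sum_{i\le l\text{ in }J}\ip{A_{il}}x^2=\|u_J\|^2\|x_J\|^2+\ip{u_J}{x_J}^2.
\end{equation}
Subtracting the case $J=M$ from the case $J=D\cup M$ gives
\[
\ip x{\Sigma x}=\beta'\|x_D\|^2+s'\|x_M\|^2+\ip{u_D}{x_D}^2+2\ip{u_D}{x_D}\ip{u_M}{x_M}.
\]
Thus $\Sigma=\beta'$ on $\R^D\cap u_D^\perp$, and $\Sigma=s'$ on
$\R^M\cap u_M^\perp$. In the basis $u_D/\sqrt{s'}$, $u_M/\sqrt{\alpha'}$ it equals
\[
\begin{pmatrix}\beta'+s'&\sqrt{s'\alpha'}\\\sqrt{s'\alpha'}&s'\end{pmatrix},
\]
which has determinant $2s'^2$. (If $u_M=0$, omit the second basis vector.) This
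gives (a) and (b). The coordinates of $b^\theta/\sqrt N$ in this basis are
$(\la s'-p)/\sqrt{s'}$ and $(\la-\theta)\sqrt{\alpha'}$. Its remaining part lies in
$\R^D$ and has squared norm $\|\xi_D\|^2/N-p^2/s'$. Inverting the $2\times2$ matrix
gives (c).
\end{proof}

\subsection{Separating the scales}\label{sec:scales}
Let $u=u^{(N)}$ be unit vectors whose profiles converge to $(w,\nu)$. Since
$\sqrt k\,w_{k+1}\to0$, we can choose $R(k)$ with $R(k)/\sqrt k\to\infty$ and
$R(k)w_{k+1}\to0$, such that $\pm R(k)$ are not atoms of $\nu$. Let $S$ consist of
$k$ coordinates of $u$ that approximate $w_1,\dots,w_k$. Put
$D=\{l\notin S:|y_l|\le R(k)\}$, and let $M$ be the rest. Now let $k=k_N\to\infty$
slowly enough, and write $R=R(k)$. Then:
\begin{enumerate}
\item[(i)] $u_S\to w$ in $\ell^2$, and the empirical law of $y_D$ tends to $\nu$
in $W_2$;
\item[(ii)] $R\|u_{S^c}\|_\infty\to0$, $R^2/\sqrt N\to0$, and $\sqrt k=o(R)$;
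\item[(iii)] $|M|\le N/R^2$, and so $\|H_{S,S\cup M}\|\le C\sqrt{k(k+|M|)/N}\to0$.
\end{enumerate}
In particular $(s',\alpha')\to(s,\alpha)$. So $\alpha\ge0$ for every limit of
profiles.

\subsection{The small ball estimate}
\begin{prop}\label{prop:ball}
Let $u$ be as in Section \ref{sec:scales}, with $a<1$. Fix $\la\in\R$,
$\eps\in(0,1)$ and $\Theta\ge1$, and let
\[
\ell=\limsup_N\frac1N\log\P(\|(H-\la)u\|\le\eps,\ \|H\|\le\Theta).
\]
Then $\ell\le\ell_0:=\log\eps+\frac12-\frac12\log\beta$. If $s\ge s_0>0$, then
also $\ell\le\ell_0-G-K_z+C\eps$ for every finitely supported $z$. Here $C$ depends
only on $\mu,\la,\Theta,\|z\|$ and $s_0$.
\end{prop}

\begin{proof}
\emph{Step 1: anti-concentration.} Condition on the entries that are not free. Let
$\widetilde\P$ be a law under which the free entries are independent and uniformly
bounded, with variances $1+o(1)$ uniformly. We claim that, uniformly in $b$,
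\begin{equation}\label{anti}
\widetilde\P(\|r_D\|\le\eps\sqrt N)\le e^{N\ell_0+o(N)}.
\end{equation}
Let $n=|D|=N-o(N)$, and let $\chi_e$ be the characteristic function of $X_e$. The
probability is at most
\[
e^{N/2}\,\widetilde\E e^{-\|r_D\|^2/2\eps^2}\le e^{N/2}\Big(\frac{\eps^2}{2\pi}\Big)^{n/2}
\int_{\R^D}\prod_e|\chi_e(\ip{A_e}x)|\,e^{-\eps^2\|x\|^2/2}\,dx.
\]
Fix $\beta_0<\beta$. By (i), there is $\delta>0$ such that
$\|u_J\|^2\le(\beta-\beta_0)/2$ for all $J\subset D$ with $|J|\le\delta N$. Fix a
large $L$, and split the integral according to the set $J=\{l:|x_l|>L\}$.

If $|J|\le\delta N$, keep only the free pairs that avoid $J$. For these,
$|\ip{A_e}x|\le2L\|u_{S^c}\|_\infty\to0$, so
$|\chi_e(\ip{A_e}x)|\le\exp(-(\frac12-o(1))\ip{A_e}x^2)$. By \eqref{complete}, the
sum of their squared arguments is at least $(\beta'-\|u_J\|^2)\|x_{D\setminus J}\|^2$.
Hence the product is at most $\exp(-\beta_0\|x_{D\setminus J}\|^2/2)$. If
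$|J|>\delta N$, bound the product by one. With
$\kappa_L=\int_{|x|>L}e^{-\eps^2x^2/2}dx\le1$, the integral is at most
\[
\big(\sqrt{2\pi/\beta_0}+\kappa_L\big)^n+2^n\kappa_L^{\delta N}\big(\sqrt{2\pi}/\eps\big)^n.
\]
Letting $N\to\infty$, $L\to\infty$ and $\beta_0\uparrow\beta$ in this order proves
\eqref{anti}. The choice $\widetilde\P=\P$ gives $\ell\le\ell_0$.

\emph{Step 2: tilting the free entries.} Assume $s\ge s_0$. Let
$\theta=\ip{u_M}{Hu_M}/\alpha'$, with $\theta=0$ if $u_M=0$. By (iii), the event in
the statement implies the event
\[
\mathcal A=\big\{|\theta|\le\Theta,\ \|\xi_D\|\le\Theta\sqrt N,\
\|H_{SD}u_D-\la u_S\|\le2\eps\big\},
\]
which does not depend on the free entries. On $\mathcal A$ we have
\begin{equation}\label{constraints}
p=\ip{u_S}{H_{SD}u_D}=\la a+O(\eps),\qquad
\frac1N\sum_{l\in D}y_l\sum_{j\in S}z_jX_{jl}=\la\ip zw+O(\eps).
\end{equation}
Work on $\mathcal A$, and let $t=\Sigma^{-1}b^\theta$. By Lemma \ref{lem:cov},
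$\|t\|=O(\sqrt N)$, $\|t_D\|_\infty=O(R)$ and $t_M=O(\sqrt N)u_M$. So (ii) gives
$\max_e|\ip{A_e}t|\to0$, and therefore
\[
\sum_e\Lambda(\ip{A_e}t)=\tfrac12\ip t{\Sigma t}+o(N).
\]
The definition of $\theta$ and (iii) give
$\ip t{b-b^\theta}=-\ip{t_M}{\xi_M}=o(N)$. Tilt each free entry $X_e$ by
$e^{\ip{A_e}tX_e}$. The tilted law satisfies the assumptions of Step 1. On
$\{\|r\|\le\eps\sqrt N\}$ we have
$\sum_e\ip{A_e}tX_e\ge\ip tb-\eps\sqrt N\|t\|$. Hence the conditional probability
of this event is at most
\[
\exp\big(N\ell_0-\tfrac12\ip{b^\theta}{\Sigma^{-1}b^\theta}+O(\eps N)\big)
\le\exp\Big(N\ell_0-\frac{\|\xi_D\|^2}{2\beta}-Ng(\theta)+O(\eps N)\Big),
\]
by \eqref{anti}, \eqref{quad} and \eqref{constraints}.

\emph{Step 3: the remaining entries.} The blocks $S\times D$ and $M\times M$ are
independent. By \eqref{constraints}, the expectation of
$e^{-\|\xi_D\|^2/2\beta}$ over the event $\{\|H_{SD}u_D-\la u_S\|\le2\eps\}$ is at
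most
\[
e^{-N\la\ip zw+O(\eps N)}\prod_{l\in D}\E\exp\Big(y_l\ip zX-\frac{\ip{u_S}X^2}{2\beta}\Big)
=e^{-NK_z+O(\eps N)}.
\]
Here we used (i). The logarithm of a factor is uniformly Lipschitz in $y_l$ and
continuous in $u_S\in\ell^2$.

For the other block, fix $x>0$ and condition on $\{\theta\ge x\}$. Let $m$ be the
conditional mean of $(X_{ij})_{i,j\in M}$, with its diagonal set to zero. Then
$\la_{\max}(m)\ge x\sqrt N-C$. The conditional law has relative entropy
$-\log\P(\theta\ge x)$. Relative entropy with respect to a product measure is
superadditive, so
\[
-\log\P(\theta\ge x)\ge\sum_{i<j}\Lambda^*(m_{ij})\ge c_+(x\sqrt N-C)_+^2.
\]
The same holds for $-\theta$ with $c_-$. Splitting $[-\Theta,\Theta]$ into short
intervals gives $\E e^{-Ng(\theta)}\mathbf 1_{|\theta|\le\Theta}\le e^{-NG+o(N)}$.
\end{proof}

\section{Large deviation upper bound}\label{sec:upper}
We prove Proposition \ref{prop:upper}. Fix $\sx=(\la,w,\nu)$. If $\alpha<0$, then
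by Section \ref{sec:scales} a small ball around $\sx$ contains no state for large
$N$. So assume $\alpha\ge0$. By Lemma \ref{lem:spec}, it suffices to prove the
bound on the event $\cG\cap\{\|H\|\le\Theta\}$, for each fixed $\Theta$.

\subsection{Complete localization}
Suppose $a=1$, so that $s=0$. There are positive numbers $\eps_k\to0$ with the
following property. For each $k$, a unit vector close enough to $w$ in $\mathcal W$
is within Euclidean distance $\eps_k$ of a copy of $w^{(k)}$ placed on some set $S$
of $k$ coordinates. There are at most $N^k$ such copies. So for small $\delta$, on
$\cE(\sx,\delta)$ one of them satisfies $\|(H-\la)w^{(k)}\|\le C\eps_k$.

Since $\|H_{SS}\|\to0$, this is impossible for large $k$ if $\la\ne0$. If $\la=0$,
we use the rows outside $S$. For any $t>0$ the probability is at most
\[
N^ke^{C^2t\eps_k^2N}\big(\E e^{-t\ip{w^{(k)}}X^2}\big)^{N-k}.
\]
Let $N$, $k$ and $t$ tend to infinity in this order. This gives the rate
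$-\log\P(\ip wX=0)$.

\subsection{The general case}
Suppose $a<1$. By a diagonal argument, it suffices to bound the probability of
$\cE_N=\cE(\sx,\delta_N)\cap\cG\cap\{\|H\|\le\Theta\}$ for an arbitrary sequence
$\delta_N\to0$. Fix a small $\eps>0$. Let $U_N$ be the set of sums $v+\zeta$, where
$v$ is a unit vector with profile within $\delta_N$ of $(w,\nu)$,
$\|\zeta\|\le\sqrt\eps$ and $\|\zeta\|_\infty\le N^{-1/3}$.

Let $(\la_j,v_j)$ be an orthonormal system of eigenpairs of $H$. On $\cG$, by
\eqref{logdet}, the ellipsoid
\[
\Big\{\zeta:\sum_j\max(|\la_j-\la|,\sqrt\eps)^2\ip\zeta{v_j}^2\le\eps^2\Big\}
\]
has volume $(2\pi e\eps^2/N)^{N/2}e^{-NV_\eps+o(N)}$, where
$V_\eps=\int\log\max(|x-\la|,\sqrt\eps)\,d\sigma(x)$. Its semi-axes are at most
$\sqrt\eps$. So the coordinates of a uniform point in it are sub-Gaussian with
variance $O(1/N)$, and $\|\zeta\|_\infty\le N^{-1/3}$ on at least half of its
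volume. On $\cE_N$, translate this half by the eigenvector with state near $\sx$.
Fubini's theorem gives
\begin{equation}\label{KR}
\P(\cE_N)\le\Big(\frac N{2\pi e\eps^2}\Big)^{N/2}e^{NV_\eps+o(N)}\vol(U_N)
\sup_{u\in U_N}\P\big(\|(H-\la)u\|\le\eps+\delta_N,\ \|H\|\le\Theta\big).
\end{equation}

We first bound the volume. For $u\in U_N$ we have $\|\sqrt Nu\|^2\le4N$, and $L_u$
lies in the closed ball $B_\eps$ of radius $2\sqrt\eps$ around $\nu$. Compare
Lebesgue measure with $\gamma_x^{\otimes N}$, where $\gamma_x$ is centered Gaussian
of variance $x$. Sanov's theorem gives
\[
\limsup_N\frac1N\log\big(N^{N/2}\vol(U_N)\big)\le\frac12\log(2\pi x)+\frac2x
-\inf_{B_\eps}\Ent(\cdot|\gamma_x).
\]
As $\eps\downarrow0$ and then $x\to\infty$, the right side tends to $h(\nu)$.

For the supremum in \eqref{KR}, choose near-maximizers $u$. Pass to a subsequence
that realizes the upper limit and along which the profiles of $u/\|u\|$ converge,
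say to $(w_\eps,\nu_\eps)$. Since $\|\zeta\|_\infty\to0$, we have
$w_\eps=(1+O(\sqrt\eps))w$. Since $W_2$ is weakly lower semicontinuous, we have
$W_2(\nu_\eps,\nu)=O(\sqrt\eps)$. So for fixed $z$, the values of $\beta$ and (if
$s>0$) of $G$ and $K_z$ at $(\la,w_\eps,\nu_\eps)$ tend to those at $\sx$ as
$\eps\downarrow0$. Apply Proposition \ref{prop:ball} to $u/\|u\|$ with radius
$\eps(1+2\sqrt\eps)$, and let $\eps\downarrow0$ in \eqref{KR}.

If $h(\nu)=-\infty$, the first bound of that proposition shows that $\P(\cE_N)$ is
superexponentially small. Otherwise $s>0$, and the second bound gives
\[
\limsup_N\frac1N\log\P(\cE_N)\le V(\la)+h(\nu)-\tfrac12\log(2\pi\beta)-G-K_z.
\]
Optimizing over $z$ completes the proof.\qed

\section{A local limit lower bound}\label{sec:steer}
Let $A_1,\dots,A_n,b\in\R^d$ and $\tau>0$. For $0\le k\le n$, put
\[
\Sigma_k=\tau^2\mathrm{Id}+\sum_{l>k}A_lA_l^\tr,\qquad
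\kappa_k=\ip{A_k}{\Sigma_k^{-1}A_k}\quad(k\ge1).
\]

\begin{lemma}[Steering]\label{lem:steer}
There are $\omega_0,C>0$, depending only on $\mu$, with the following property.
Suppose that $n$, $\|b\|$ and $1/\tau$ are at most $N^{20}$. Suppose that for some
$\omega\in(0,\omega_0]$ and all $k$,
\begin{equation}\label{steerhyp}
|\ip{A_k}{\Sigma_0^{-1}b}|\le\omega,\qquad\kappa_k\le\omega^2/\log^4N.
\end{equation}
Then for large $N$,
\[
-\log\E\exp\Big(-\frac{\|b-\sum_kA_kX_k\|^2}{2\tau^2}\Big)
\le\frac{1+C\omega}2\Big(\ip b{\Sigma_0^{-1}b}+\log\det(\Sigma_0/\tau^2)\Big)+1.
\]
\end{lemma}

\begin{proof}
We define a law $\Q$ for $(X_1,\dots,X_n)$ one coordinate at a time. Put
\[
t_k=\Sigma_k^{-1}\Big(b-\sum_{l\le k}A_lX_l\Big),\qquad m_k=\ip{A_k}{t_{k-1}},
\qquad\Delta_k=X_k-m_k.
\]
If $|m_k|\le2\omega$, draw $X_k$ from the tilted law
$e^{\vartheta_kx-\Lambda(\vartheta_k)}d\mu(x)$ with mean $m_k$. Otherwise set
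$\vartheta_k=0$ and draw $\Delta_k$ from $\mu$. In both cases the $\Delta_k$ are
bounded martingale differences with conditional variance $1+O(\omega)$. Since
$\Sigma_{k-1}=\Sigma_k+A_kA_k^\tr$,
\begin{equation}\label{mart}
t_k=t_{k-1}-\Delta_k\Sigma_k^{-1}A_k.
\end{equation}

Thus $m_k-\ip{A_k}{t_0}=-\sum_{l<k}\ip{A_k}{\Sigma_l^{-1}A_l}\Delta_l$, with
deterministic coefficients. The Sherman--Morrison formula reads
\[
\Sigma_l^{-1}A_lA_l^\tr\Sigma_l^{-1}=(1+\kappa_l)(\Sigma_l^{-1}-\Sigma_{l-1}^{-1}).
\]
So the squared coefficients sum to at most
$2\ip{A_k}{\Sigma_{k-1}^{-1}A_k}\le2\kappa_k$. By Azuma's inequality and
\eqref{steerhyp}, the event $\Omega=\{\max_k|m_k|\le2\omega\}$ satisfies
$\Q(\Omega^c)\le2ne^{-c\log^4N}$.

Let $q_k=\ip{t_k}{\Sigma_kt_k}$. Then $q_0=\ip b{\Sigma_0^{-1}b}$ and
$q_n=\|b-\sum_kA_kX_k\|^2/\tau^2$. By \eqref{mart},
$q_k=q_{k-1}-m_k^2-2m_k\Delta_k+\kappa_k\Delta_k^2$. Since
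$\sum_k\log(1+\kappa_k)=\log\det(\Sigma_0/\tau^2)$, we obtain
\begin{equation}\label{energy}
\E_\Q\Big(q_n+\sum_km_k^2\Big)\le q_0+(1+C\omega)\log\det(\Sigma_0/\tau^2).
\end{equation}

On $\Omega$, the logarithm of the density of $\Q$ with respect to $\mu^{\otimes n}$
is $\sum_k(\Lambda^*(m_k)+\vartheta_k\Delta_k)$. For any event
$\Omega'\subset\Omega$, Jensen's inequality therefore gives
\begin{equation}\label{jensen}
\log\E\big(e^{-q_n/2}\mathbf 1_{\Omega'}\big)\ge\log\Q(\Omega')
-\E_\Q\Big(\frac{q_n}2+\sum_k\Lambda^*(m_k)+\sum_k\vartheta_k\Delta_k\,\Big|\,\Omega'\Big).
\end{equation}
Take $\Omega'=\Omega$, on which $\Lambda^*(m_k)\le(1+C\omega)m_k^2/2$. The sum
$\sum_k\vartheta_k\Delta_k$ has mean zero and is $O(n)$. The right side of
\eqref{energy} is polynomially bounded, and $\Q(\Omega^c)$ is smaller than any
power of $1/N$. The claim follows from \eqref{energy}.
\end{proof}

\section{Large deviation lower bound}\label{sec:lower}
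We prove Proposition \ref{prop:lower}.

\subsection{Reductions}
\begin{lemma}\label{lem:dual}
The number $K$ in \eqref{defK} is the minimum of
\[
\Ent(\pi|\nu\otimes\mu^{\otimes\N})+\E_\pi\ip wX^2/(2\beta)
\]
over laws $\pi$ of $(Y,X)$ such that $Y\sim\nu$ and $\E_\pi YX_j=\la w_j$ for all $j$.
\end{lemma}

\begin{proof}
Up to an additive constant, the cost is the relative entropy of $\pi$ with respect
to $\nu\otimes\mu_w$, where $d\mu_w\propto e^{-\ip wX^2/2\beta}d\mu^{\otimes\N}$.
So it is convex and has compact level sets. The maps $\pi\mapsto\E_\pi YX_j$ are
affine and continuous on laws with first marginal $\nu$. Hence the minimal cost
under the first $k$ constraints is a convex lower semicontinuous function of their
values. By the Gibbs variational principle, its Legendre transform at $z\in\R^k$
is the integral in \eqref{defK}. By the Fenchel--Moreau theorem, this minimal cost
equals $\sup_{z\in\R^k}K_z$. Let $k\to\infty$ and use compactness.
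\end{proof}

Fix $\sx=(\la,w,\nu)$ with $I(\sx)<\infty$. Since $I^-$ is lower semicontinuous, we
may replace $\sx$ by points $\sx_k\to\sx$ with $\limsup_kI(\sx_k)\le I(\sx)$.

If $a=1$, use the points $(0,\sqrt{1-\eta}\,w,\gamma_\eta)$ with $\eta\downarrow0$.
Their rates tend to $-\log\P(\ip wX=0)$ by \eqref{center}, whose proof used only
the definition of $I$. So we may assume that $h(\nu)$ is finite.

Next use the points $(\la,w^{(k)},\nu)$. Let $\pi$ be optimal in Lemma
\ref{lem:dual}. Replace the $X_j$ with $j>k$ by independent variables of law $\mu$.
The new law is admissible for $w^{(k)}$, and its relative entropy is no larger.
The variable $Z=\ip{w-w^{(k)}}X$ satisfies $\E e^{cZ^2/\|w-w^{(k)}\|^2}\le2$, so
the entropy inequality gives $\E_\pi Z^2\to0$. Since $G$ is continuous, the rates
behave as required.

From now on $w\in\R^k$, and $\pi$ is an optimal law on $\R\times\R^k$. Let $\theta$
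attain the minimum in \eqref{defG}; note that $\theta=0$ if $\alpha=0$. Fix
$\delta>0$ and put $\tau=N^{-20}$.

\subsection{The test vectors}\label{sec:test}
We split the indices into consecutive intervals $S,M,D_0,D_1,D_2,T$, and write
$D=D_0\cup D_1\cup D_2$. We take $|S|=k$, $|D_2|=\lceil N^{3/5}\rceil$ and
$|T|=\lceil N^{9/10}\rceil$. The sets $M$ and $D_1$, of size $o(N)$, are specified
below, and $D_0$ takes up the remaining indices.

\subsubsection*{The block $M$}
If $\alpha=0$, let $M$ be empty. If $\theta\ne0$, choose by \eqref{cpm} a symmetric
matrix $m$ with a unit eigenvector $\phi$, whose eigenvalue $\theta_0$ has the sign
of $\theta$, such that
\[
\frac{\theta^2}{2\theta_0^2}\sum_{i,j}\Lambda^*(m_{ij})\le c(\theta)+\delta.
\]
Let $q=\lfloor\theta\sqrt N/\theta_0\rfloor$. If $\theta=0<\alpha$, take the
$1\times1$ matrix $m=0$, with $\phi=1$ and $q=\lfloor\sqrt N\rfloor$. Let $M$ have
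one group of $q$ indices for each row $i$ of $m$, and put $u=\phi_i\sqrt{\alpha/q}$
on the $i$-th group. Then $|M|=O(\sqrt N)$, $\|u_M\|^2=\alpha$ and
$\|u_M\|_\infty=O(N^{-1/4})$.

Consider the product law in which the off-diagonal entries between groups $i$ and
$j$ have mean $m_{ij}$ and relative entropy $\Lambda^*(m_{ij})$. Its total relative
entropy is at most $N(c(\theta)+\delta)$. Under it,
$\E\|H_{MM}u_M-\theta u_M\|^2=O(N^{-1/2})$. The entropy inequality gives
\begin{equation}\label{Mblock}
\P(\mathcal B)\ge e^{-N(c(\theta)+\delta)-o(N)},\qquad
\mathcal B=\{\|H_{MM}u_M-\theta u_M\|\le N^{-1/8}\}.
\end{equation}

\subsubsection*{The block $D_0$}
The density of $\pi$ with respect to $\mathrm{Leb}\otimes\mu^{\otimes k}$ has a
$\pi$-integrable logarithm, with mean $\Ent(\pi|\nu\otimes\mu^{\otimes k})-h(\nu)$.
Sample between $N/2$ and $N$ independent points from $\pi$ conditioned on
$|Y|\le\log N$. The conditioned laws have density at most $2$ with respect to
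$\pi$, so the weak law of large numbers holds uniformly.

Hence there is a sequence $\eta_N\to0$, with $\eta_N\ge1/\log N$ and independent of
the sample size, with the following property. Let $\mathcal T$ be the set of
configurations $(y_l,(X_{jl})_{j\in S})_{l\in D_0}$ such that
\begin{itemize}
\item $|y_l|\le\log N$ for all $l$, and the empirical law of the $y_l$ is within
$\eta_N$ of $\nu$;
\item the averages over $l$ of $y_l^2$, $y_lX_{jl}$ and $(\sum_jw_jX_{jl})^2$ are
within $\eta_N$ of their means under $\pi$.
\end{itemize}
Then $\mathcal T$ has sampling probability $1-o(1)$. Applying the law of large
numbers to the logarithm of the density, we get
\begin{equation}\label{typical}
(\mathrm{Leb}\otimes\mu^{\otimes k})^{\otimes D_0}(\mathcal T)
\ge\exp\big(Nh(\nu)-N\Ent(\pi|\nu\otimes\mu^{\otimes k})-o(N)\big).
\end{equation}

\subsubsection*{The other coordinates}
Let $|D_1|=\lceil\sqrt{\eta_N}\,N\rceil$. Let $\cY$ be the set of
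$y\in\R^{D_0\cup D_1}$ such that $y_{D_1}\in[1,2]^{D_1}$ and $y_{D_0}$ satisfies
those conditions above that involve $y$ alone. For $y\in\cY$ put $u_l=y_l/\sqrt N$
on $D_0\cup D_1$. Put $u_S=(|D_0|/N)w$ and $u_T=0$. On the $l$-th index of $D_2$,
let $u$ equal $N^{-1/2}e^{-l/(2\sqrt N)}$.

Uniformly over $\cY$, we have $\|u_D\|^2\to s$ and $\|u\|\to1$, and the profile of
$\hat u=u/\|u\|$ tends to $(w,\nu)$. Moreover, with $\kappa=N^{-2/5}$,
\begin{equation}\label{graded}
u_l^2\le\kappa\Big(\tau^2+\sum_{l'\in D,\ l'>l}u_{l'}^2\Big)\qquad(l\in M\cup D).
\end{equation}
Indeed, for $l\in M$ the sum is at least $s/2$. For $l\in D_0\cup D_1$ it is at
least $\|u_{D_2}\|^2\ge cN^{-1/2}$. On the first half of $D_2$ it is at least
$c\sqrt Nu_l^2$. On the second half, $u_l^2\le e^{-N^{1/10}/2}\le\kappa\tau^2$.

We use the notation of Section \ref{sec:cov} for this $u$. For an index set $J$, put
\[
\Phi_J=\exp\big(-\|r_J\|^2/(2\tau^2)\big),\qquad\Phi=\Phi_{T^c}\Phi_T.
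\]
Since $u_T=0$, the weight $\Phi_{T^c}$ depends only on the minor $H_{T^cT^c}$.

\subsection{The annealed lower bound}
\begin{prop}\label{prop:annealed}
We have $\int_\cY\E\Phi_{T^c}\,dy\ge Z_Ne^{-o(N)}$, where
\[
Z_N=\tau^N\beta^{-N/2}e^{N(h(\nu)-G-K-\delta)}.
\]
\end{prop}

\begin{proof}
Fix a configuration in $\mathcal T$, a point $y_{D_1}\in[1,2]^{D_1}$, and a block
$H_{MM}$ in $\mathcal B$. All estimates below are uniform in these choices.

\emph{The free entries.} Fix the rows in $S$ arbitrarily, subject to the choices
above. We apply Lemma \ref{lem:steer} to \eqref{resid}, with the free pairs in
lexicographic order and $\omega=N^{-1/10}$. Here $\Sigma_0=\Sigma+\tau^2\mathrm{Id}$,
and $\|\Sigma_0^{-1}-\Sigma^{-1}\|=O(\tau^2)$.

We have $\|b\|=O(\sqrt N)$, $\|b_D\|_\infty=O(\log N)$ and
$\|b_M\|_\infty=O(N^{1/4})$. By Lemma \ref{lem:cov}(b), the same bounds hold for
$\Sigma_0^{-1}b$. Since $\|u_D\|_\infty\le N^{-1/2}\log N$ and
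$\|u_M\|_\infty=O(N^{-1/4})$, we get
$\ip{A_e}{\Sigma_0^{-1}b}=O(N^{-1/4}\log N)$. This is the first condition in
\eqref{steerhyp}.

For the second, fix a free pair $e=(i,l)$ with $i\le l$, so that $l\in D$. Let
$J=\{l'\in D:l'>i\}$. The pairs after $e$ include all pairs inside $J$, and all
pairs $(i,l')$ with $l'\in D$ and $l'>l$. By \eqref{complete},
\[
\mathfrak q:=\ip x{\Sigma_ex}\ge\tau^2\|x\|^2+\|u_J\|^2\|x_J\|^2
+\sum_{l'\in D,\ l'>l}(x_iu_{l'}+x_{l'}u_i)^2.
\]
By \eqref{graded} at $i$, we have $u_i^2\|x_J\|^2\le\kappa\mathfrak q$. It follows
that
\[
x_i^2\Big(\tau^2+\sum_{l'\in D,\ l'>l}u_{l'}^2\Big)\le2\mathfrak q+2u_i^2\|x_J\|^2\le4\mathfrak q.
\]
By \eqref{graded} at $l$, this gives $x_i^2u_l^2\le4\kappa\mathfrak q$. If $l>i$,
then $l\in J$, so also $x_l^2u_i^2\le\kappa\mathfrak q$. In all cases
$\ip{A_e}x^2\le10\kappa\mathfrak q$ for every $x$. Thus $\kappa_e\le10\kappa$, as
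required.

Now $\|b-b^\theta\|=o(\sqrt N)$, $p=\la a+o(1)$ and
$\|\xi_D\|^2/N=\E_\pi\ip wX^2+o(1)$. Also $\omega N\log N=o(N)$. So Lemmas
\ref{lem:cov} and \ref{lem:steer} show that the mean of $\Phi_{D\cup M}$ over the
free entries is at least
\begin{equation}\label{freeblock}
\tau^N\beta^{-N/2}\exp\big(-N\E_\pi\ip wX^2/(2\beta)-Ng(\theta)-o(N)\big).
\end{equation}

\emph{The rows in $S$.} Fix the entries in $S\times(S\cup M)$ arbitrarily. For
$j\in S$, write $r_j=\sum_{l\in D_1\cup D_2}u_lX_{jl}-b_j$. The definitions of
$\mathcal T$ and $u_S$ give $b_j=O(\eta_N\sqrt N+N^{1/4})=O(\eta_N\sqrt N)$. Apply
Lemma \ref{lem:steer} with $d=1$ and $\omega=\omega_0$. Here
$\sqrt{\eta_N}\le\Sigma_0\le1$, so $|u_lb_j|/\Sigma_0=O(\sqrt{\eta_N})$. The second
condition in \eqref{steerhyp} follows from \eqref{graded}. The resulting cost is
$O(\eta_N^{3/2}N+\log N)$. So the mean of $\Phi_S$ over the entries in
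$S\times(D_1\cup D_2)$ is at least $e^{-o(N)}$.

Multiply this by \eqref{freeblock}, \eqref{Mblock} and \eqref{typical}, and use
Lemma \ref{lem:dual}.
\end{proof}

\subsection{Isolating the eigenvalue}
Fix $y\in\cY$. We first show that a row which is weighted to be almost orthogonal
to $u$ can still detect every other direction.

\begin{lemma}\label{lem:row}
Let $X\in\R^{T^c}$ have independent coordinates of law $\mu$. For every unit vector
$\psi\in\R^{T^c}$ with $|\ip\psi{\hat u}|\le\frac12$,
\[
\E\Big(e^{-\ip Xu^2/2\tau^2}\mathbf 1_{|\ip X\psi|\ge1/2}\Big)\ge N^{-C}.
\]
\end{lemma}

\begin{proof}
Label $M\cup D$ by $1,\dots,n$. Draw $X_S$ from $\mu^{\otimes k}$. Then draw the
other coordinates from the law $\Q$ in the proof of Lemma \ref{lem:steer}, with
$d=1$, $A_l=u_l$, $b=-\ip{u_S}{X_S}=O(1)$ and $\omega=N^{-1/10}$. The conditions
\eqref{steerhyp} hold by \eqref{graded}, since $\Sigma_0\ge s/2$.

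Put $\rho_l=\Sigma_l^{-1}\sum_{l'>l}u_{l'}\psi_{l'}$ for $0\le l\le n$. From
$X_l=\Delta_l+u_lt_{l-1}$ and \eqref{mart},
\begin{equation}\label{rowmart}
\ip X\psi=\sum_{j\in S}(\psi_j-\rho_0u_j)X_j+\sum_{l=1}^n(\psi_l-\rho_lu_l)\Delta_l.
\end{equation}
Expanding the squares verifies the identity
\[
\Sigma_{l-1}\rho_{l-1}^2+\frac{\Sigma_l}{\Sigma_{l-1}}(\psi_l-\rho_lu_l)^2
=\Sigma_l\rho_l^2+\psi_l^2.
\]
Summing over $l$ gives
\[
\sum_l(\psi_l-\rho_lu_l)^2\ge\|\psi_{M\cup D}\|^2-\Sigma_0\rho_0^2
\ge\|(\psi-\rho_0u)_{M\cup D}\|^2.
\]
So the squared coefficients in \eqref{rowmart} have sum
$\varsigma\ge\|\psi-\rho_0u\|^2\ge\frac34$. The martingale \eqref{rowmart} has
second moment $(1+o(1))\varsigma$, and fourth moment $O(\varsigma^2)$ by Azuma's
inequality. By the Paley--Zygmund inequality, the event
$\Omega'=\Omega\cap\{|\ip X\psi|\ge\frac12\}$ has $\Q(\Omega')\ge c$.

Apply \eqref{jensen} to the joint law, including $X_S$. By \eqref{energy}, the
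first two terms in the conditional expectation have mean $O(\log N)$ on $\Omega$.
The third has second moment at most $C\sum_l\E_\Q m_l^2=O(\log N)$. Conditioning on
$\Omega'$ changes these bounds only by a constant factor.
\end{proof}

\begin{prop}\label{prop:gap}
Suppose that the minor $H'=H_{T^cT^c}$ satisfies $\|(H'-\la)\hat u\|\le N^{-10}$
and has at most $CN^{7/8}$ eigenvalues within $N^{-1/8}$ of $\la$. Let
$F=H-\la+\hat u\hat u^\tr$, and let $\mathcal I$ be the event that $F$ has no
eigenvalue in $[-N^{-12},N^{-12}]$. Then
$\E(\Phi_T\mathbf 1_{\mathcal I}\mid H')\ge e^{-o(N)}$, uniformly in $y$ and $H'$.
\end{prop}

\begin{proof}
Let $F'=H'-\la+\hat u\hat u^\tr$ and $B=H_{T^cT}$. The weight $\Phi_T$ is the
product over $j\in T$ of $e^{-\ip{X^j}u^2/2\tau^2}$, where $X^j=(X_{lj})_{l\notin T}$.

\emph{Step 1: the block $B$.} Let $E$ be the spectral subspace of $F'$ for
$[-N^{-1/8},N^{-1/8}]$, and let $P$ be the projection on it. By interlacing,
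$n_0=\dim E=O(N^{7/8})$. Every unit $\psi\in E$ satisfies
\[
|\ip\psi{\hat u}|=|\ip{F'\psi}{\hat u}-\ip\psi{(H'-\la)\hat u}|\le\tfrac12.
\]
Reveal the vectors $X^j$ one at a time, and follow the operator
\[
\Gamma=N^{-2}\mathrm{Id}_E+N^{-1}\sum_{j\text{ revealed}}PX^j(PX^j)^\tr
\qquad\text{on }E.
\]
As long as $\Gamma$ has an eigenvalue below $2N^{-2}$, with unit eigenvector
$\psi$, require that the next vector satisfy $|\ip{X^j}\psi|\ge\frac12$. This
multiplies $\det\Gamma$ by
\[
1+N^{-1}\ip{PX^j}{\Gamma^{-1}PX^j}\ge N/8.
\]
Since $N^{-2n_0}\le\det\Gamma\le(CN)^{n_0}$, this can happen only $O(n_0)=o(|T|)$
times. So in the end $\Gamma\succeq2N^{-2}$, that is,
\begin{equation}\label{inject}
\|B^\tr\psi\|\ge\|\psi\|/N\qquad(\psi\in E).
\end{equation}
By Lemma \ref{lem:row}, each vector contributes a factor at least $N^{-C}$, whether
or not a requirement is imposed on it. So the mean of $\Phi_T$ over the event
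\eqref{inject} is at least $N^{-C|T|}=e^{-o(N)}$.

Assume \eqref{inject}. For any $\psi\in\R^{T^c}$ we have
$\|\psi-P\psi\|\le N\|F'\psi\|$ and
$\|P\psi\|\le N\|B^\tr\psi\|+N\|B\|\,\|\psi-P\psi\|$. Since $\|H\|\le C\sqrt N$,
this gives $\|\psi\|\le N^3(\|F'\psi\|+\|B^\tr\psi\|)$. Apply it to
$\psi=\phi_{T^c}$. Whatever the block $H_{TT}$ is, we obtain
\begin{equation}\label{UC}
\|\phi\|\le N^4(\|F\phi\|+\|\phi_T\|)\qquad(\phi\in\R^N).
\end{equation}

\emph{Step 2: the diagonal.} Fix $B$ satisfying \eqref{inject}, and fix the
off-diagonal entries of $H_{TT}$. Choose two intervals of positive $\mu$-measure at
positive distance from each other. For each $j\in T$, draw two candidates for
$X_{jj}$, independently, from $\mu$ conditioned on the two intervals. Put
$\eta=N^{-12}$. Among the $2^{|T|}$ resulting diagonals, take one that maximizes
$|\det(F-\mathrm i\eta)|$, and let $\mathsf R=(F-\mathrm i\eta)^{-1}$ for this
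choice.

Switching the $j$-th candidate changes $F_{jj}$ by some $d_j$ with
$|d_j|\ge cN^{-1/2}$. It multiplies the determinant by $1+d_j\mathsf R_{jj}$. By
maximality $|1+d_j\mathsf R_{jj}|\le1$, so $|\mathsf R_{jj}|\le C\sqrt N$ for all
$j\in T$. Suppose that $F$ had a unit eigenvector $\phi$ with eigenvalue in
$[-\eta,\eta]$. Then $\operatorname{Im}\mathsf R_{jj}\ge\phi_j^2/(2\eta)$, so
$\|\phi_T\|^2\le N^2\eta=N^{-10}$. This contradicts \eqref{UC}. Hence $\mathcal I$
holds for the maximizing diagonal.

A uniformly random choice among the candidates therefore realizes $\mathcal I$ with
probability at least $2^{-|T|}$. The law of this random diagonal is at most
$C^{|T|}\mu^{\otimes T}$. So $\mathcal I$ has conditional probability at least
$(2C)^{-|T|}=e^{-o(N)}$. Since $\Phi_T$ does not depend on $H_{TT}$, the proof is
complete.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
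We have $Z_N\ge e^{-CN\log N}$, $\mathrm{Leb}(\cY)\le(2\log N)^N$, and all weights
are at most one. So in integrals of size at least $Z_Ne^{-o(N)}$ we may discard
events of probability $e^{-cN^{3/2}}$. We may also discard events on which the
weight is at most $e^{-N^2/2}$.

In Proposition \ref{prop:annealed}, discard the event $\|r_{T^c}\|>N\tau$ and the
event that Lemma \ref{lem:spec}(b) fails for the rescaled minor $H'$. On what
remains, Proposition \ref{prop:gap} applies. Then discard $\cG^c$ and the event
$\|r\|>N\tau$. This gives
\begin{equation}\label{planted}
\int_\cY\E\big(\Phi\,\mathbf 1_{\mathcal I\cap\cG\cap\{\|r\|\le N\tau\}}\big)\,dy
\ge Z_Ne^{-o(N)}.
\end{equation}

On the event in \eqref{planted}, $\|(H-\la)\hat u\|\le N^{-19}$. Also $H$ has at
most one eigenvalue, counted with multiplicity, within $N^{-12}$ of $\la$.
Otherwise some unit vector $\phi\perp\hat u$ would satisfy
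$\|F\phi\|=\|(H-\la)\phi\|\le N^{-12}$. Hence $H$ has a simple eigenvalue within
$N^{-19}$ of $\la$, with a unit eigenvector within $O(N^{-7})$ of $\hat u$. So for
any fixed $\delta'>0$ the event $\cE^\circ(\sx,\delta')$ occurs. By Fubini's
theorem,
\begin{equation}\label{fub}
\P(\cE^\circ(\sx,\delta'))\cdot\sup_{H\in\cG}\int_\cY\Phi\,dy\ge Z_Ne^{-o(N)}.
\end{equation}

It remains to bound the supremum. Let $n=|D_0\cup D_1|=N-O(N^{9/10})$. On $\cY$ we
have $1\le e^{1-\|y\|^2/2N}$. Insert this factor and integrate over $\R^n$. The
Gaussian integral is at most $e(2\pi\tau^2)^{n/2}(\det\Xi)^{-1/2}$, where $\Xi$ is
the principal minor of $(H-\la)^2+\tau^2/N$ on $D_0\cup D_1$. By interlacing and
\eqref{logdet},
\[
\det\Xi\ge(CN)^{-(N-n)}\det\big((H-\la)^2+\tau^2/N\big)\ge e^{2NV(\la)-o(N)}.
\]
So the supremum in \eqref{fub} is at most $(2\pi\tau^2)^{N/2}e^{-NV(\la)+o(N)}$.
The powers of $\tau$ cancel, and
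\[
I^-(\sx)\le\tfrac12\log(2\pi\beta)-h(\nu)-V(\la)+G+K+\delta.
\]
Letting $\delta\downarrow0$ completes the proof.\qed

\end{document}
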